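\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\tr}{tr}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Tin}{\mathcal{T}_{\mathrm{in}}}
\newcommand{\Tout}{\mathcal{T}_{\mathrm{out}}}
\newcommand{\one}{\mathbf{1}}

\title{No Algorithm Distinguishes Algebraic Spaces from Schemes}
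\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is undecidable whether a smooth proper algebraic space over $\overline{\QQ}$ is a scheme. This holds in every sufficiently large dimension, and already for quotients of smooth complete varieties by free involutions. As an application, schematic fibers are not computable, and no algorithm decides whether a proper good moduli space is a scheme.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A moduli space obtained from the valuative criteria of \cite{AHLH} is an algebraic space, and further work is needed to find out whether it is a scheme. Both outcomes occur in practice. Bridgeland moduli spaces for the distinguished component of the stability manifold are projective \cite{MY}, while some of the compactifications of $M_g$ in \cite{GMP} are not schemes.

Fernandez Herrero, Wei{\ss}mann, and Zhang \cite{FHWZ} gave a general criterion. They attach to a point $x$ of an integral separated algebraic space $X$ a closed subspace $\Fib_x(X)$, the \emph{schematic fiber}, and prove that $x$ has an open neighborhood which is a scheme exactly when $\dim\Fib_x(X)=0$. The schematic fiber is cut out by all functions that are regular at $x$ and vanish there. One would like to replace this by a test with finitely many steps.

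If $X$ is a scheme, then a search for an affine cover will confirm it. The difficulty is to certify that $X$ is \emph{not} a scheme. Hironaka's quotient of a smooth complete threefold by a free involution \cite[App.~B, Ex.~3.4.2]{Har} has a simple certificate, a numerically trivial curve. In Koll\'ar's examples \cite{Kol06} an unstable orbit plays this role. We show that there is no general finite test, even for spaces of Hironaka's form.

\begin{theorem}[Theorem~\ref{thm:main}]\label{intro:main}
For every sufficiently large $n$, there is no algorithm which, given a smooth complete variety $T$ of dimension $n$ over $\overline{\QQ}$ with a free involution $\sigma$, decides whether the smooth proper algebraic space $T/\sigma$ is a scheme.
\end{theorem}

More precisely, we turn a Turing machine into a pair $(T,\sigma)$ such that $T/\sigma$ is a scheme if and only if the machine halts. For the invariants of \cite{FHWZ} and for moduli spaces, this has the following consequence.

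\begin{corollary}[Corollary~\ref{cor:main}]
No algorithm computes the dimension of the schematic fiber at a point of a smooth proper algebraic space. No algorithm decides whether the proper good moduli space of a smooth quotient stack is a scheme.
\end{corollary}

The proof has a combinatorial and a geometric half. The first is a statement about reflection groups.

\begin{theorem}[Theorem~\ref{thm:tits}, Remark~\ref{rem:tits}]\label{intro:tits}
There is a right-angled Coxeter group, with a fixed integral reflection representation, for which it is undecidable whether a given rational three-dimensional subspace meets the interior of the Tits cone.
\end{theorem}

We realize the reflections by birational involutions. Flopping then converts the question in Theorem~\ref{intro:tits} into the question whether one particular orbit of an involution on a smooth variety has an affine neighborhood. That variety is not complete, and we have no control over its other orbits. The geometric half removes both defects.

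\begin{theorem}[Theorem~\ref{thm:isolate}, Corollary~\ref{cor:isolate}]
Let $V$ be a smooth variety with an involution, and let $O\subset V$ be an orbit consisting of two points. One can construct a smooth complete variety $T$ with a free involution $\sigma$ such that $T/\sigma$ is a scheme if and only if $O$ lies in an affine open subset of $V$.
\end{theorem}

The known general results in this area are criteria. Besides \cite{FHWZ}, they include the Chevalley--Kleiman criterion \cite{Kle,Ben} and the projectivity criterion of Villalobos-Paz \cite{VP}. Undecidable problems in algebraic geometry are surveyed in \cite{Poo}; we know of no earlier one concerning the property of being a scheme. Theorem~\ref{intro:main} says nothing about low dimensions or about deciding projectivity, and we have not tried to make $n$ small.

Several of our tools come from elsewhere. Complete intersections whose movable cone is a Tits cone were studied by Cantat--Oguiso \cite{CO} and Y\'a\~nez \cite{Yan}. Carvalho \cite{Car} encodes the queue of a tag system as the discrepancy between the input and the output of a transducer on a free group. We adapt this idea so that the transducer is induced by reflections. Viewing a pair of Fuchsian groups as one group acting on $2\times2$ matrices goes back to Mess \cite{Mes}. The affine bundle in Theorem~\ref{thm:isolate} is a degenerate form of the Jouanolou--Thomason device \cite[\S4]{Wei}.

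\subsection*{Outline of the paper}
In Section~\ref{sec:affine} we describe finite sets with an affine neighborhood in terms of cones of divisors, and we show how to isolate an orbit. In Section~\ref{sec:tits} we encode the halting problem in a Tits cone. In Section~\ref{sec:flops} we realize this cone by divisors on a smooth variety. In Section~\ref{sec:applications} we combine these results and deduce the applications.

\subsection*{Some notation and conventions}
The ground field is $k=\overline{\QQ}$. A variety is an integral separated $k$-scheme of finite type, and its points are $k$-points. As input to an algorithm, a variety is given by finitely many affine charts with gluing data, and a morphism is given by formulas on charts. Line bundles are written additively. An open subset is \emph{big} if its complement has codimension at least $2$. We write $\one=(1,\dots,1)$.

We use the following standard facts without comment.
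\begin{enumerate}[(1)]
\item Finite subsets of quasi-projective varieties have affine neighborhoods. Hence, if $f$ is a quasi-projective morphism, $S$ is finite, and $f(S)$ has an affine neighborhood, then so does $S$.
\item The complement of a non-empty affine open subset of a smooth variety is the support of an effective divisor \cite[Tag 0BCU]{SP}.
\item If every orbit of an involution $\sigma$ on a variety $T$ has an affine neighborhood, then the quotient exists as a variety \cite[Exp.~V, \S1]{SGA1}. If $\sigma$ is free, then $T\to T/\sigma$ is a finite \'etale map to an algebraic space. So a point of $T/\sigma$ is \emph{schematic}, meaning that it has an open neighborhood which is a scheme, exactly when the corresponding orbit has an affine neighborhood.
\end{enumerate}

\section{Affine neighborhoods of finite sets}\label{sec:affine}

In this section, we attach to each point of a smooth variety a cone of divisor classes. We use these cones to pass from a single orbit on an open variety to all orbits on a complete one.

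\subsection{Local ample cones}
The following cones are variants of the orbit cones of \cite{BH}.

\begin{definition}[Local ample cone]
Let $z$ be a point of a smooth variety $Z$. The set $\Omega_z=\Omega_z(Z)\subseteq\Pic(Z)_\QQ$ consists of the positive rational multiples of the classes of those effective divisors $D$ for which $Z\setminus D$ is an affine neighborhood of $z$.
\end{definition}

\begin{lemma}\label{lem:cones}
Let $Z$ be a smooth variety, $z\in Z$, and $M\in\Pic(Z)$.
\begin{enumerate}[(i)]
\item If $L\in\Omega_z$ and $M$ has a section not vanishing at $z$, then $L+\lambda M\in\Omega_z$ for all rational $\lambda\ge0$.
\item Let $D$ be effective with $Z\setminus D$ affine. For $c\gg0$ we have $cD+M\in\Omega_y$ for all $y\notin D$. In particular, if $L\in\Omega_z$, then $L+\varepsilon M\in\Omega_z$ for all small rational $\varepsilon>0$.
\item If $f\colon Z'\to Z$ is an affine morphism of smooth varieties and $f(z')=z$, then $f^*\Omega_z\subseteq\Omega_{z'}$.
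\item If $Z'\subseteq Z$ is a big open subset containing $z$, then $\Omega_z(Z')=\Omega_z(Z)$.
\item A finite set $S\subset Z$ has an affine neighborhood if and only if $\bigcap_{y\in S}\Omega_y\neq\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
On an affine variety, the non-vanishing locus of a section of a line bundle is affine. This gives (i), and (iii) is immediate.

Suppose that $U=Z\setminus D$ is affine. For $c\gg0$, a given section of $M|_U$ extends to a section of $cD+M$ vanishing on $D$. Its non-vanishing locus is then an affine open subset of $U$. Applying this to finitely many generators of $M|_U$ proves (ii). Applying it to a function that vanishes on $U\setminus Z'$ but not at $z$ gives $\Omega_z(Z)\subseteq\Omega_z(Z')$ in (iv). Conversely, if $Z'\setminus D'$ is affine, then its complement in $Z$ has pure codimension $1$, so it is the closure of $D'$.

In (v), the complement of an affine neighborhood of $S$ gives a common class. Conversely, a common class yields sections $s_y$ of a single line bundle, each with affine non-vanishing locus containing $y$. This bundle is ample on the union of these loci, which is therefore quasi-projective.
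\end{proof}

For line bundles $\mu_1,\dots,\mu_l$ on $Z$, put $\PP(\mu_1,\dots,\mu_l)=\operatorname{Proj}\operatorname{Sym}(\bigoplus\mu_\alpha)$. Let $\xi$ be the tautological class and $\zeta_\alpha\in H^0(\xi-\mu_\alpha)$ the homogeneous coordinates. For $L\in\Pic(Z)$, every section of $h\xi+L$ has the form
\begin{equation}\label{eq:sections}
\sum_{|\kappa|=h}s_\kappa\zeta^\kappa,\qquad s_\kappa\in H^0\Big(Z,\,L+\sum_\alpha\kappa_\alpha\mu_\alpha\Big).
\end{equation}

\begin{lemma}\label{lem:bundle}
Let $z\in\PP(\mu_1,\dots,\mu_l)$ lie over $y\in Z$. Let $\mu$ be a rational convex combination of those $\mu_\alpha$ with $\zeta_\alpha(z)\ne0$. If $L+\mu\in\Omega_y$, then $\xi+L\in\Omega_z$.
\end{lemma}

\begin{proof}
Clearing denominators gives a section $s\zeta^\kappa$ of a multiple of $\xi+L$ that does not vanish at $z$, where $\kappa\neq0$ and $\{s\ne0\}\subseteq Z$ is affine. Its non-vanishing locus is affine over $\{s\neq0\}$.
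\end{proof}

\subsection{Isolating an orbit}

\begin{theorem}\label{thm:isolate}
Let $V$ be a smooth variety with an involution $\sigma$, and let $v\in V$ with $v':=\sigma v\ne v$. Then there exist a smooth complete variety $T$ with an involution $\sigma$, invariant open subsets $T'\subseteq T$ and $V'\subseteq V$ with $v\in V'$, an equivariant quasi-projective morphism $p\colon T'\to V'$, and a section $\eta$ of $p$, such that:
\begin{enumerate}[(a)]
\item $\eta(v')=\sigma\eta(v)$;
\item every orbit in $T\setminus p^{-1}\{v,v'\}$ has an affine neighborhood;
\item $\dim T$ is bounded by a function of $\dim V$.
\end{enumerate}
\end{theorem}

The section $\eta$ is not required to be equivariant away from $\{v,v'\}$.

\begin{proof}
Replace $V$ by the union of an affine neighborhood of $v$ and its translate. By Kronecker's theorem, an open subset of an $n$-dimensional affine variety is covered by $n+1$ affine opens. So we can choose all the affine covers below with cardinality bounded in terms of $\dim V$, and this will give (c).

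\smallskip\noindent\textit{Step 1: a section with good orbits.}
Cover $V\setminus\{v,v'\}$ by affine opens $U_i$. Fix $i$, and let $A$ be a line bundle with a section $\theta$ whose non-vanishing locus is $U_i$. Let $D$ be the complement of an affine neighborhood of $v$ that does not contain $v'$, and put $B=cD$ with $c\gg0$. As in the proof of Lemma~\ref{lem:cones}, there are sections
\[
\beta\in H^0(2A+B),\qquad\beta'\in H^0(2A+\sigma^*B)
\]
with $\beta(v)\ne0=\beta(v')$ and $\beta'(v')\ne0=\beta'(v)$.

The involution lifts to $P_i=\PP(A,\sigma^*A,-B,-\sigma^*B)$. The lift preserves $\xi$ and exchanges $\zeta_1$ with $\zeta_2$ and $\zeta_3$ with $\zeta_4$. The map $(\theta,0,\beta,\beta')$ to the line bundle $2A$ defines a section $\eta_i$ of $P_i$ over an open set containing $U_i$, $v$ and $v'$. We have
\[
\eta_i(v)=[0:0:1:0],\qquad\eta_i(v')=[0:0:0:1]=\sigma\eta_i(v).
\]
For $y\in U_i$, Lemma~\ref{lem:bundle} gives $\xi\in\Omega_{\eta_i(y)}$, and by symmetry $\xi\in\Omega_{\sigma\eta_i(y)}$. So the orbit of $\eta_i(y)$ has an affine neighborhood.

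Let $V'$ be an invariant open neighborhood of $v$ on which all $\eta_i$ are defined. Let $P\to V'$ be the fiber product of the $P_i$, with its section $\eta=(\eta_i)$. Then (a) holds. Put $C=\eta(V')\cup\sigma\eta(V')$, a closed subset of $P$ with its reduced structure. Every orbit in $C$ not lying over $\{v,v'\}$ has an affine neighborhood in $P$.

\smallskip\noindent\textit{Step 2: the orbits outside $C$.}
Choose sections $f_\alpha$ of line bundles $M_\alpha$ on $P$ whose non-vanishing loci form an affine cover of $P\setminus C$. Choose sections $\theta_\gamma$ of line bundles $A_\gamma$ whose non-vanishing loci form an affine cover of $P$. By Lemma~\ref{lem:cones}(ii), there is $c>0$ such that $cA_\gamma-M_\alpha\in\Omega_y$ whenever $\theta_\gamma(y)\ne0$.

In the total space of $\bigoplus_{\alpha,\gamma}(M_\alpha-cA_\gamma)$, with tautological sections $t_{\alpha\gamma}$, define $J_1$ by the equations
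\[
\sum_\gamma\theta_\gamma^c\,t_{\alpha\gamma}=f_\alpha\qquad\text{for all }\alpha.
\]
This is an affine space bundle over $P$, and it contains the zero section over $C$. At a point $j\in J_1$ not lying over $C$, some $\theta_\gamma t_{\alpha\gamma}$ is non-zero. Then $cA_\gamma-M_\alpha\in\Omega_j$ by Lemma~\ref{lem:cones}(iii). Adding the class of $t_{\alpha\gamma}$ gives $0\in\Omega_j$ by Lemma~\ref{lem:cones}(i).

Put $J=J_1\times_P\sigma^*J_1$, with the involution exchanging the factors. It is a smooth variety, affine over $J_1$, with an equivariant section over $C$. Thus $\eta$ lifts to $J$, and (a) still holds. At all points not over $C$ we have $0\in\Omega_j(J)$, so their orbits have affine neighborhoods. By Step 1, the same is therefore true of every orbit in
\[
J^*:=J\setminus(\text{the fibers over }v\text{ and }v').
\]

\smallskip\noindent\textit{Step 3: compactification.}
By Nagata's theorem, $V'$ is open in a complete variety $\overline V$, and $J$ is open in a variety $\overline J$ projective over $\overline V$. We may assume that everything is equivariant, by taking closures in the product of a compactification with its translate. Let $F\subset\overline J$ be the preimage of $\{v,v'\}$.

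The quotient $Q=J^*/\sigma$ is a variety. Choose a compactification $\overline Q$, and let $\widetilde Q$ be its normalization in $k(J)$. Then $\widetilde Q$ is a second compactification of $J^*$.

A proper morphism that is an isomorphism over an open set is dominated by a blowup with center outside that set \cite[Tag 081T]{SP}. We apply this twice. First, some blowup $Q'\to\widetilde Q$ with center outside $J^*$ maps to $\overline J$. Second, the blowup of $\overline J$ in some closed subscheme $R$ disjoint from $J^*$ maps to $Q'$. The latter map is projective, because its composite with $Q'\to\overline J$ is. Hence $\operatorname{Bl}_R\overline J$ is projective over $\overline Q$.

Let $R'$ be the schematic closure of $R\setminus F$; it is disjoint from $J$. Blow up $\overline J$ in the product of the ideals of $R'$ and $\sigma R'$. Let $T$ be an equivariant projective resolution of the result that is an isomorphism over $J$ \cite[Thm.~3.36]{Kol07}. Let $T'$ be the preimage of $V'$, and let $p\colon T'\to V'$ be the projection.

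The variety $T\setminus p^{-1}\{v,v'\}$ is quasi-projective over $\operatorname{Bl}_R\overline J$, and hence over $\overline Q$. Its map to $\overline Q$ is invariant, since it is so on $J^*$. Thus each of its orbits maps to a single point of $\overline Q$, which proves (b).
\end{proof}

\begin{corollary}\label{cor:isolate}
Let $T,T',V',p,\eta$ be any data as in Theorem~\ref{thm:isolate}, and let $E$ be an elliptic curve. Let $\sigma$ act on $\widetilde T=T\times E\times\PP^l$ by the given involution on $T$, by a translation of order two on $E$, and trivially on $\PP^l$. This action is free. Let $x\in\widetilde T/\sigma$ be the image of a point lying over $\eta(v)$. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $\widetilde T/\sigma$ is a scheme;
\item $x$ is schematic;
\item $\{v,v'\}$ has an affine neighborhood in $V$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (iii). As $p$ is quasi-projective, the orbits in $p^{-1}\{v,v'\}$ have affine neighborhoods. By (b), all orbits in $T$ do, and hence so do all orbits in $\widetilde T$. This is (i), which implies (ii).

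Assume (ii), and let $\mathcal U\subset\widetilde T$ be an affine neighborhood of the orbit over $x$. By (a), for general $u\in E\times\PP^l$ the affine slice $\mathcal U\cap(T\times\{u\})$ contains both $\eta(v)$ and $\eta(v')$. Shrink it to an affine neighborhood of these two points inside $T'$. Its preimage under the closed immersion $\eta$ is an affine neighborhood of $\{v,v'\}$.
\end{proof}

\section{Tag systems versus Tits cones}\label{sec:tits}

In this section, we construct the Coxeter group of Theorem~\ref{intro:tits}. The picture behind the construction is a reflection group acting on $\PP^1(\RR)\times\PP^1(\RR)$, whose limit set is the graph of a decreasing function on a Cantor set. If the machine runs forever, the diagonal meets this graph. If the machine halts, the diagonal passes through a gap.

\subsection{Tits cones}

\begin{definition}[Cartan datum]
A \emph{Cartan datum} of rank $r$ is a symmetric $r\times r$ matrix $(m_{ij})$ of non-negative integers with zero diagonal. Let $W$ be the free product of $r$ groups of order two, with generators $s_i$. It acts on $\RR^r$ by
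\[
(s_id)_i=-d_i,\qquad(s_id)_j=d_j+2m_{ij}d_i\quad(j\neq i).
\]
The \emph{Tits cone} is $W\cdot\RR^r_{\ge0}$. We use an open and a closed approximation to it:
\begin{align*}
\Tin&=W\cdot\RR^r_{>0},\\
\Tout&=\{d:(wd)_i+(wd)_j\ge0\text{ for all }w\in W\text{ and all }i,j\text{ with }m_{ij}=1\}.
\end{align*}
For a direct sum of Cartan data, each of these sets is the product of those of the summands.
\end{definition}

\begin{example}[Binary forms]\label{ex:forms}
Let $r=3$ and $m_{ij}=1$ for $i\neq j$. Identify $d\in\RR^3$ with the form $f=d_1y^2+d_2x^2+d_3(x-y)^2$. Then $s_3$ is the substitution $x\mapsto-x$, and $W$ acts on the hyperbolic plane of positive definite forms through the reflections in the sides of an ideal triangle. The translates of this triangle tile the plane, so $\Tin$ is dense in the cone of positive definite forms. Moreover $d_2+d_3=f(1,0)$, and the orbit of $[1:0]$ is dense in $\PP^1(\RR)$. So every form in $\Tout$ is positive semidefinite.
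\end{example}

\begin{theorem}\label{thm:tits}
There are a Cartan datum, of some rank $r$, and an algorithm that assigns to each Turing machine a three-dimensional rational subspace $\Lambda\subset\RR^r$, with the following properties.
\begin{enumerate}[(i)]
\item If the machine halts, then $\Lambda\cap\Tin\ne\emptyset$.
\item If it does not halt, then $\Lambda\cap\Tout$ lies in a proper linear subspace of $\Lambda$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section.

\subsection{A queue of reduced words}
We use the universality of $2$-tag systems \cite{CM}, see also \cite{Rog}, in the following form. There are a finite alphabet $\Gamma$ with a letter $\star$, words $\mathsf P(c)$ over $\Gamma$ for $c\in\Gamma$, and an algorithm assigning to each Turing machine a word $\mathbf c$ over $\Gamma$, such that the machine halts if and only if $\star$ occurs in the recursively defined sequence
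\[
c_0c_1c_2\cdots=\mathbf c\,\mathsf P(c_0)\mathsf P(c_2)\mathsf P(c_4)\cdots.
\]
In the usual formulation, a universal tag system stops only when its halting letter reaches the head. To obtain the form above, let that letter produce a new letter $\star$.

Insert a new blank letter $\square$ after every letter of $\mathbf c$ and of every $\mathsf P(c)$, and let $\mathsf P(\square)$ be empty. From now on we thus have
\begin{equation}\label{eq:tag}
c_0c_1c_2\cdots=\mathbf c\,\mathsf P(c_0)\mathsf P(c_4)\mathsf P(c_8)\cdots,\qquad c_i=\square\text{ for odd }i.
\end{equation}

Let $\Sigma$ be the alphabet consisting of four letters $t,h,p,z$ and of the \emph{triggers} $a_{c,j}$, for $c\ne\star$ and $1\le j\le|\mathsf P(c)|$. Order it so that
\[
t<(\text{the triggers, in any order})<h<p<z.
\]
A \emph{syllable} is a non-zero power of a letter. A word is \emph{reduced} if it is written as a product of syllables in which adjacent ones have different letters. Define the \emph{blocks}
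\[
\beta(\star)=h^{-1},\qquad\beta(c)=A_c\,t^{-1}A_c^{-1}\quad(c\ne\star),\qquad\text{where }A_c=a_{c,1}a_{c,2}\cdots a_{c,|\mathsf P(c)|}.
\]

Consider the pairs $(q,a)$ with $q\in\{0,1,2,3\}$ and $a\in\Sigma\setminus\{t,h\}$. Number them $n=1,\dots,N$, by decreasing $q$ and, for fixed $q$, by increasing $a$. For the pair $(q,a)$ with number $n$, put $\gamma_n=t^qat^{-q}$ and
\[
B_n=\begin{cases}\beta(j\text{-th letter of }\mathsf P(c))&\text{if }(q,a)=(0,a_{c,j}),\\ p^{-1}&\text{otherwise.}\end{cases}
\]
Put also $\gamma_0=t^4$ and $B_0=t^{-4}$. For $0\le n\le N$, let $\delta_n=z^nB_nz^{-n}$.

\begin{definition}[The queue]\label{def:queue}
If $\mathbf c=c_0\cdots c_l$, start with the reduced word
\[
g=p\,\beta(c_0)\,p\,\beta(c_1)\cdots p\,\beta(c_l)\,p.
\]
A head reads the word from left to right, one syllable at a time. Its \emph{phase} $q\in\{0,1,2,3\}$ is the sum modulo $4$ of the exponents of $t$ read so far.
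\begin{itemize}
\item On $a^e$ with $a\neq t,h$, it \emph{emits} $(n,e)$, where $n$ is the number of $(q,a)$.
\item On $t^e$, write $q+e=4e'+q'$ with $0\le q'\le3$. It emits $(0,e')$ if $e'\ne0$, and nothing otherwise.
\item On reaching a power of $h$, it stops.
\end{itemize}
At the $j$-th emission $(n_j,e_j)$, the word $z^{n_j-n_{j-1}}B_{n_j}^{e_j}$ is appended on the right. Here $n_0=0$, and $B_{n_j}^{e_j}$ is written in reduced form.
\end{definition}

\begin{lemma}\label{lem:queue}
The word always remains reduced, never ends in a power of $z$, and always has an unread syllable. After $j$ emissions, let $\omega$ be the whole word, $u$ the part read, and $q$ the phase. Then
\begin{equation}\label{eq:queue}
u=\gamma_{n_1}^{e_1}\cdots\gamma_{n_j}^{e_j}\,t^q,\qquad\omega=g\,\delta_{n_1}^{e_1}\cdots\delta_{n_j}^{e_j}\,z^{n_j}
\end{equation}
in the free group on $\Sigma$. The head stops if and only if the Turing machine halts.
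\end{lemma}

\begin{proof}
Two consecutive emissions come either from adjacent syllables, which have different letters, or from syllables separated by a power of $t$ that emits nothing and so changes the phase. In both cases $n_j\ne n_{j-1}$. Also $n_1\neq0$, because $g$ begins with $p$. Neither $g$ nor any $B_n$ involves $z$, so appending causes no cancellation or merging of syllables. Whenever the head reads a syllable with letter other than $t$, a new such syllable is appended. Hence the head never runs out. The identities \eqref{eq:queue} follow by induction.

We claim that at all times the word is a concatenation of the blocks $\beta(c_0),\beta(c_1),\dots$ of an initial part of \eqref{eq:tag}, interspersed with powers of $p$, $z$ and $t^4$. Assume this for the word written so far. Every block other than $\beta(\star)$ lowers the phase by $1$, so the head enters $\beta(c_i)$ in phase $-i$ modulo $4$. For odd $i$, this block contains no trigger. For even $i$ and $c_i\ne\star$, the head reads $A_{c_i}$ in phase $-i$ and $A_{c_i}^{-1}$ in an odd phase.

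So triggers are read in phase $0$ precisely in the words $A_{c_i}$ with $4\mid i$. They have exponent $1$, and reading them appends the blocks of $\mathsf P(c_i)$ in order, separated by powers of $z$. Every other emission appends only powers of $p$, $z$ and $t^4$. This proves the claim. The head therefore reaches a power of $h$ exactly when $\star$ occurs in \eqref{eq:tag}.
\end{proof}

\subsection{Reflections on $2\times2$ matrices}
Equip $M_2(\RR)$ with the symmetric bilinear form $\langle M,M'\rangle=\frac12\tr(M\operatorname{adj}M')$, whose quadratic form is the determinant. For $x,y\in\RR$, put
\[
\nu(x,y)=\begin{pmatrix}x&-xy\\1&-y\end{pmatrix},\qquad\text{so that}\qquad2\langle\nu(x,y),\nu(x',y')\rangle=(x-x')(y-y').
\]
This is the rank one matrix with image $x\in\PP^1(\RR)$, kernel $y\in\PP^1(\RR)$, and lower left entry $1$. For subsets of $\RR$, we write $I\le I'$ if $x\le x'$ for all $x\in I$ and $x'\in I'$, and similarly for $<$.

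\begin{situation}\label{sit:boxes}
Let $I_1\le\dots\le I_l$ and $J_1\ge\dots\ge J_l$ be compact intervals in $\RR$ of positive length. Let $\rho_i\in\mathrm{SL}_2(\ZZ)$ be congruent to the identity modulo $2$, and suppose that $\rho_i$ maps the closure of $\PP^1(\RR)\setminus J_i$ onto $I_i$. Then $\rho_i(\infty)\ne\infty$, and we change the sign of $\rho_i$ if necessary to make its lower left entry positive. Define
\[
s_iM=M-2\langle M,\rho_i\rangle\rho_i,\qquad s_i(x,y)=(\rho_iy,\rho_i^{-1}x),\qquad d(M)=\big(-\langle M,\rho_i\rangle\big)_i\in\RR^l.
\]
A point $(x,y)\in\RR^2$ is \emph{exterior to the $i$-th box} $I_i\times J_i$ if either $x\le I_i$ and $y\ge J_i$, or $x\ge I_i$ and $y\le J_i$. It is \emph{exterior} if this holds for all $i$, and \emph{strictly exterior} if it holds for all $i$ with strict inequalities.
\end{situation}

\begin{lemma}\label{lem:boxes}
In Situation~\ref{sit:boxes}, the following hold.
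\begin{enumerate}[(i)]
\item The numbers $m_{ij}=-\langle\rho_i,\rho_j\rangle$ for $i\ne j$ are positive integers. The map $d$ is $W$-equivariant for the Cartan datum they define.
\item If $\mathbf x$ is strictly exterior, then $d(\nu(\mathbf x))\in\RR^l_{>0}$.
\item If $\mathbf x$ is exterior and $w\in W$, then $w\mathbf x\in\RR^2$, and $w\nu(\mathbf x)$ is a positive multiple of $\nu(w\mathbf x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa_i>0$ be the lower left entry of $\rho_i$, and put $a_i=\rho_i(\infty)\in I_i$ and $b_i=\rho_i^{-1}(\infty)\in J_i$. Then
\[
\rho_i=\kappa_i\nu(a_i,b_i)-\kappa_i^{-1}\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\rho_i(y)=a_i-\frac1{\kappa_i^2(y-b_i)}.
\]
It follows that
\begin{align}
2\langle\nu(x,y),\rho_i\rangle&=\kappa_i(x-a_i)(y-b_i)+\kappa_i^{-1},\label{eq:pair1}\\
2\langle\rho_i,\rho_j\rangle&=\kappa_i\kappa_j(a_i-a_j)(b_i-b_j)+\kappa_i/\kappa_j+\kappa_j/\kappa_i.\label{eq:pair2}
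\end{align}
The map $\rho_i$ sends $\max J_i$ to $\min I_i$ and $\min J_i$ to $\max I_i$. So the upper left and the lower right corner of the $i$-th box both satisfy $(x-a_i)(y-b_i)=-\kappa_i^{-2}$. Together with \eqref{eq:pair1}, this proves (ii).

For $i<j$, the Cauchy--Schwarz inequality gives
\begin{align*}
(a_j-a_i)(b_i-b_j)&\ge\big((\max I_i-a_i)+(a_j-\min I_j)\big)\big((b_i-\min J_i)+(\max J_j-b_j)\big)\\
&\ge(\kappa_i^{-1}+\kappa_j^{-1})^2.
\end{align*}
Hence $\langle\rho_i,\rho_j\rangle\le-1$ by \eqref{eq:pair2}. This number is an integer, because $\rho_i\rho_j^{-1}$ is congruent to the identity modulo $2$. Equivariance is immediate from the definitions, which proves (i).

We have $s_iM=-\rho_i\operatorname{adj}(M)\rho_i$. So $s_i\nu(x,y)$ has image $\rho_iy$ and kernel $\rho_i^{-1}x$, and by \eqref{eq:pair1} its lower left entry is $-\kappa_i^2(x-a_i)(y-b_i)$. If $(x,y)$ is exterior to the $i$-th box, then this entry is positive and $s_i(x,y)$ lies in the $i$-th box. Every point of the $i$-th box is exterior to all the other boxes. Now (iii) follows by induction on the length of a reduced expression for $w$.
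\end{proof}

\subsection{Encoding the queue}
Let $x_a=0,2,4,\dots$ as $a$ runs through $\Sigma$ in increasing order. For $\lambda\in\frac12\ZZ$, let $a^\lambda$ be the conjugate of $\left(\begin{smallmatrix}1&0\\8\lambda&1\end{smallmatrix}\right)$ by the translation $x\mapsto x+x_a$. These matrices are integral and congruent to the identity modulo $2$. We now allow syllables with half-integral exponents, and we let words act on $\PP^1(\RR)$ through these matrices. Put
\[
D_a^-=[x_a-\tfrac12,x_a],\quad D_a^+=[x_a,x_a+\tfrac12],\quad D_a=D_a^-\cup D_a^+,\quad D_a^c=\PP^1(\RR)\setminus D_a.
\]
In the coordinate $1/(x-x_a)$, the arc $D_a^c$ is $(-2,2)$, and $a^\lambda$ is translation by $8\lambda$. This shows the following.

\begin{enumerate}[(P1)]
\item For $\lambda\ne0$ we have $a^\lambda D_a^c\subset D_a$. The map $a^{\pm1/2}$ sends the closure of the complement of $D_a^\mp$ onto $D_a^\pm$.
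\item The intervals $a^\lambda D_a^c$ for $\lambda=\frac12,1,\frac32,\dots$ lie in $D_a^+$, are disjoint, and move to the left as $\lambda$ grows. Moreover $a^\lambda D_a^+<a^\lambda D_a^c$.
\item For a reduced word $u$ with last letter $a$, put $[u]=uD_a^c$. Then $uD_b\subset[u]$ for $b\neq a$, and $[u']\subset[u]$ if $u'$ is obtained from $u$ by appending syllables. If $u$ has $l$ syllables, then $[u]$ has length at most $25^{1-l}$.
\end{enumerate}
The last assertion holds because, for $\lambda\ne0$, the derivative of $a^\lambda$ is at most $1/25$ on $D_b$ for $b\ne a$.

For $n\ge1$, write $B_n=U_nb_n^{-1}U_n^{-1}$, where $b_n\in\{t,h,p\}$ and $U_n$ is empty or one of the words $A_c$. Let $(q,a)$ be the pair with number $n$, and let $\tau_n$ be the translation taking $x_{b_n}$ to $x_a$. Define matrices and intervals by
\begin{align*}
\rho_0^-&=t^{-1/2}g^{-1},&I_0^-&=D_t^-,&J_0^-&=gD_t^+,\\
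\rho_0^+&=t^{7/2}g^{-1},&I_0^+&=t^3D_t^+,&J_0^+&=gD_t^-,\\
\rho_n^\pm&=t^qa^{\pm1/2}\tau_n(gz^nU_n)^{-1},&I_n^\pm&=t^qD_a^\pm,&J_n^\pm&=gz^nU_nD_{b_n}^\mp.
\end{align*}

\begin{lemma}\label{lem:encode}
In the order $0^-,0^+,1^-,1^+,\dots,N^-,N^+$, these data are as in Situation~\ref{sit:boxes}. Their Cartan datum does not depend on $\mathbf c$. For $0\le n\le N$ we have
\begin{equation}\label{eq:action}
s_n^+s_n^-(x,y)=(\gamma_nx,\ g\delta_ng^{-1}y).
\end{equation}
\end{lemma}

\begin{proof}
By (P1), each matrix maps the closure of the complement of its interval $J$ onto its interval $I$. The intervals $I$ are increasing, by (P2) for the letter $t$ and by our numbering of the pairs $(q,a)$.

The word $g$ ends in $p$. So it maps the arc $D_p^c$, traversed from the right endpoint of $D_p$ through $\infty$, increasingly onto a bounded interval. Along this arc $D_z$ precedes $D_t$, whence $gD_z<gD_t$. For $n\geq1$ we have $U_nD_{b_n}\subset D_z^c$, so that
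\begin{equation}\label{eq:J}
J_n^\pm\subset gz^nD_z^c\subset gD_z.
\end{equation}
Also $J_n^-\ge J_n^+$ for all $n$, since all our maps preserve the orientation. By (P2) for the letter $z$, the intervals $J$ are decreasing.

The entry $m_{ij}$ equals $\frac12|\tr(\rho_i\rho_j^{-1})|$, and $g$ cancels in this product. Finally, $s_n^+s_n^-$ acts on the first coordinate by $\rho_n^+(\rho_n^-)^{-1}=\pm\gamma_n$, and on the second by $(\rho_n^+)^{-1}\rho_n^-=\pm g\delta_ng^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tits}]
Take the direct sum of the Cartan data of Lemma~\ref{lem:encode} and Example~\ref{ex:forms}. The map
\[
M\mapsto f_M(x)=\langle M,\nu(x,x)\rangle
\]
is an isomorphism from traceless matrices to polynomials of degree at most two. We identify these with binary forms, and hence with $\RR^3$ as in Example~\ref{ex:forms}. Put
\[
\Lambda=\{(d(M),f_M):\tr M=0\}\subset\RR^{2N+2}\oplus\RR^3.
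\]
This is a three-dimensional rational subspace, computable from $\mathbf c$.

After $j$ emissions of the queue, put $w_j=(s_{n_1}^+s_{n_1}^-)^{e_1}\cdots(s_{n_j}^+s_{n_j}^-)^{e_j}$. By \eqref{eq:queue} and \eqref{eq:action},
\begin{equation}\label{eq:wj}
w_j(x,y)=(ut^{-q}x,\ \omega z^{-n_j}g^{-1}y).
\end{equation}

\smallskip\noindent\textit{Case (i): the machine halts.}
When the head stops, we have $\omega=u\omega'$, where $\omega'$ begins with a power of $h$. The interval $t^qD_h$ is disjoint from all the intervals $I_n^\pm$. Let $n\geq0$ be the largest index with $I_n^+<t^qD_h$, and put
\[
x^*=t^q\omega'z^{n+1/2-n_j}(\infty),\qquad y^*=gz^{n+1/2}(\infty).
\]
The word $\omega'z^{n+1/2-n_j}$ is reduced and $\infty\in D_z^c$, so $x^*\in t^qD_h$. By \eqref{eq:J} and (P2), the point $y^*$ is strictly less than $J_{n'}^\pm$ for $n'\le n$ and strictly greater than $J_{n'}^\pm$ for $n'>n$. Thus $(x^*,y^*)$ is strictly exterior.

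By \eqref{eq:wj}, both coordinates of $w_j(x^*,y^*)$ equal $x_1:=\omega z^{n+1/2-n_j}(\infty)$. By Lemma~\ref{lem:boxes}, the traceless matrix $M_1=\nu(x_1,x_1)$ has $d(M_1)$ in the open set $\Tin$ of the first summand. The polynomial $f_{M_1}=\frac12(x-x_1)^2$ lies in the closure of the set $\Tin$ of the second summand. A suitable small traceless perturbation of $M_1$ therefore gives a point of $\Lambda\cap\Tin$.

\smallskip\noindent\textit{Case (ii): the machine does not halt.}
We have $\rho_0^+=\pm t^4\rho_0^-$ and $\tr t^4=2$. By Lemma~\ref{lem:boxes}(i), the sign is negative and $m_{0^-0^+}=1$. So $\rho_0^-+\rho_0^+=(1-t^4)\rho_0^-$ has rank one, image $x_t$, kernel $gx_t$, and positive lower left entry. It is thus a positive multiple of $\nu(\mathbf x_0)$, where $\mathbf x_0=(x_t,gx_t)$. The point $\mathbf x_0$ is the common corner of the first two boxes, so it is exterior.

Let $(d(M),f_M)\in\Lambda\cap\Tout$. The definition of $\Tout$ gives $\langle M,w(\rho_0^-+\rho_0^+)\rangle\le0$ for all $w$. By Lemma~\ref{lem:boxes}(iii),
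\begin{equation}\label{eq:negative}
\langle M,\nu(w_j\mathbf x_0)\rangle\le0\qquad\text{for all }j.
\end{equation}
The head runs forever. Consider the infinitely many moments at which it has just read a syllable with letter other than $t$, so that $n_j\neq0$. By \eqref{eq:wj} and (P3), both coordinates of
\[
w_j\mathbf x_0=(ux_t,\ \omega z^{-n_j}x_t)
\]
then lie in $[u]$. These intervals are nested, and their lengths tend to $0$. Hence these points converge to a point $(x_\infty,x_\infty)$, which is independent of $M$.

Now \eqref{eq:negative} gives $f_M(x_\infty)\le0$. But $f_M$ is positive semidefinite by Example~\ref{ex:forms}. So $\Lambda\cap\Tout$ lies in the proper subspace of $\Lambda$ defined by $f_M(x_\infty)=0$.
\end{proof}

\section{Tits cones via flops}\label{sec:flops}

In this section, we turn the subspace $\Lambda$ into a finite set of points on a smooth variety. Fix a Cartan datum $(m_{ij})$ of rank $r$. The main step is the following.

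\begin{proposition}\label{prop:variety}
There is a smooth rational variety $Y'$ with $\Pic(Y')=\ZZ^r$, together with points $y_0,y_1,\dots,y_r$, such that:
\begin{enumerate}[(i)]
\item every class in $\ZZ^r_{\ge0}$ is effective, and every effective class lies in $\Tout$;
\item $\Omega_{y_0}\supseteq\Tin\cap\QQ^r$;
\item for $1\leq i\leq r$, we have $\Omega_{y_i}\supseteq s_i\QQ^r_{>0}$, and every section of a class $d$ with $d_i>0$ vanishes at $y_i$.
\end{enumerate}
\end{proposition}

\subsection{A universal complete intersection}
Let $E_i$ be a vector space of dimension $2+\sum_jm_{ij}$, and let $\PP(E_i)$ be its space of lines. Let $\mathbb A$ be the affine space parametrizing one quadratic form $Q_i$ on each $E_i$, together with $m_{ij}$ bilinear forms $b_{ij}^\alpha$ on $E_i\times E_j$ for each pair $i<j$. Define
\[
Y=\Big\{Q_i(x_i)=0,\ b_{ij}^\alpha(x_i,x_j)=0\text{ for all }i,j,\alpha\Big\}\subset\prod_i\PP(E_i)\times\mathbb A.
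\]
This is a vector bundle over $\prod\PP(E_i)$. So $Y$ is smooth and rational, and $\Pic(Y)=\ZZ^r$, with basis the hyperplane classes $H_i$. Classes in $\ZZ^r_{\ge0}$ are globally generated, and classes in $\ZZ_{>0}^r$ are ample.

Let $\pi_i\colon Y\to\prod_{j\ne i}\PP(E_j)\times\mathbb A$ be the proper morphism forgetting $x_i$. At a point of $Y$, the bilinear equations involving $x_i$ give $\dim E_i-2$ linear forms on $E_i$. Let $K_i\ni x_i$ be their common kernel. Let $N_i\subset Y$ be the closed set where $\dim K_i>2$ or $Q_i|_{K_i}=0$. It is a union of fibers of $\pi_i$.

Fix $x_1,\dots,x_r$ and let the coefficients vary. The linear forms are then arbitrary forms on $E_i/x_i$, so they become dependent only in codimension $2$. When $K_i$ is a plane, the vanishing of $Q_i$ on $K_i$ imposes two further linear conditions. Thus $N_i$ has codimension at least $2$.

\begin{lemma}[Involutions]\label{lem:involution}
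There is an involution $\iota_i$ of $Y\setminus N_i$ with $\pi_i\iota_i=\pi_i$ that acts on $\Pic(Y\setminus N_i)=\ZZ^r$ as $s_i$. There is a point $y_0\in Y^\circ:=Y\setminus\bigcup N_i$ fixed by all $\iota_i$.
\end{lemma}

\begin{proof}
On $Y\setminus N_i$, the spaces $K_i$ form a vector bundle of rank two with determinant $-\sum_jm_{ij}H_j$. Let $\iota_i$ replace $x_i$ by the second zero of $Q_i$ on $\PP(K_i)$. In a local frame $x_i,u$ of $K_i$, this zero is spanned by the non-zero vector
\[
Q_i(u)\,x_i-\big(Q_i(x_i+u)-Q_i(u)\big)\,u.
\]
The vector is linear in $x_i$, quadratic in $u$, and unchanged by adding a multiple of $x_i$ to $u$. Hence
\[
\iota_i^*\cO(-H_i)\cong\cO(-H_i)\otimes\big(K_i/\cO(-H_i)\big)^{\otimes2}.
\]
This says that $\iota_i^*H_i=-H_i+2\sum_jm_{ij}H_j$. The other $H_j$ are fixed.

To find $y_0$, fix $x_1,\dots,x_r$ and take general bilinear forms vanishing there, so that every $K_i$ is a plane. Take for $Q_i$ the square of a linear form that vanishes on $x_i$ but not on $K_i$.
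\end{proof}

\begin{lemma}\label{lem:effective}
Every effective class on $Y$ lies in $\Tout$, and $\Omega_{y_0}(Y)\supseteq\Tin\cap\QQ^r$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:involution} and~\ref{lem:cones}(iv), both the set of effective classes and $\Omega_{y_0}(Y)$ are $W$-invariant. The latter contains the ample classes $\QQ^r_{>0}$, which proves the second assertion.

For the first, it suffices to show that $d_i+d_j\ge0$ when $d$ is effective and $m_{ij}=1$. Consider the map forgetting both $x_i$ and $x_j$. On a general fiber, the linear equations coming from the other variables confine each of $x_i$ and $x_j$ to a projective plane. The remaining equations are general of bidegrees $(2,0)$, $(0,2)$ and $(1,1)$ on $\PP^2\times\PP^2$. So a dense open subset of $Y$ is covered by irreducible complete curves on which $d$ has degree $4(d_i+d_j)$.
\end{proof}

\begin{lemma}[Flopping lines]\label{lem:line}
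For every $i$ there is a fiber $\ell_i\subset N_i$ of $\pi_i$ that is a line in $\PP(E_i)$ and is disjoint from $N_j$ for all $j\ne i$.
\end{lemma}

\begin{proof}
Fix a plane $K\subseteq E_i$ and points $x_j$ for $j\ne i$. Let $\mathbb A'\subset\mathbb A$ be the linear space of coefficients for which the whole line $\PP(K)\times\{(x_j)\}$ satisfies the equations. For a general element of $\mathbb A'$ we have $K_i=K$, so this line is a fiber of $\pi_i$ in $N_i$.

Fix a point of the line and an index $j\ne i$. As the coefficients vary in $\mathbb A'$, the linear forms defining $K_j$ and the form $Q_j$ are still arbitrary subject to vanishing at $x_j$. So the point lies in $N_j$ only for coefficients in a subset of $\mathbb A'$ of codimension at least $2$. As the line is one-dimensional, a general element of $\mathbb A'$ has the required property.
\end{proof}

\subsection{Performing all flops at once}

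\begin{proof}[Proof of Proposition~\ref{prop:variety}]
Let $O_i\subset Y$ be the union of those fibers of $\pi_i$ that meet no $N_j$ with $j\neq i$. It is open, because $\pi_i$ is proper. The sets $N_i^*=O_i\cap N_i$ are pairwise disjoint, and $\ell_i\subseteq N_i^*$. The set $O_i\setminus N_i$ is stable under $\iota_i$ and contained in $Y^\circ$. Therefore
\[
Y_i:=\iota_i(Y^\circ)\cup O_i=\iota_i(Y^\circ)\sqcup N_i^*
\]
is a big open subset of $Y$. Let $Y'$ be obtained by gluing $Y_1,\dots,Y_r$ along the open immersions $\iota_i\colon Y^\circ\to Y_i$.

We check that $Y'$ is separated. Otherwise, some valuation ring of $k(Y^\circ)$ has two distinct centers on $Y'$. They lie in no common chart, so they belong to $N_i^*\subset Y_i$ and $N_j^*\subset Y_j$ for some $i\ne j$. Since $\pi_i$ is proper and $\pi_i\iota_i=\pi_i$, the valuation ring has a center on the original model $Y\supset Y^\circ$, with the same image under $\pi_i$ as its center on $Y_i$. This center lies in $N_i^*$, which is a union of fibers of $\pi_i$. For the same reason it lies in $N_j^*$, a contradiction.

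Thus $Y'$ is a smooth variety, and $Y^\circ$ is big in both $Y$ and $Y'$. So $Y$ and $Y'$ have the same Picard group, the same sections, and the same cone $\Omega_{y_0}$. Assertions (i) and (ii) now follow from Lemma~\ref{lem:effective}.

Choose $y_i\in\ell_i\subset Y_i$. The class $d$ on $Y'$ restricts on the chart $Y_i\subseteq Y$ to the class $s_id$ of $Y$. If $s_id$ is ample on $Y$, then $d\in\Omega_{y_i}(Y')$ by Lemma~\ref{lem:cones}(iv). Finally, $d$ has degree $-d_i$ on the complete curve $\ell_i$, so its sections vanish at $y_i$ when $d_i>0$. This proves (iii).
\end{proof}

\begin{remark}\label{rem:tits}
By (i) and (ii), the closed set $\Tout$ contains $\Tin\cap\QQ^r$, and hence the whole Tits cone. So in Theorem~\ref{thm:tits} the machine halts if and only if $\Lambda$ meets the interior of the Tits cone. This proves Theorem~\ref{intro:tits}.
\end{remark}

\subsection{Imposing a linear subspace}
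Let $\Lambda\subset\RR^r$ be a three-dimensional subspace with a basis $\lambda_1,\lambda_2,\lambda_3\in\ZZ^r$. Let $\mu_i\in\ZZ^r$ have $i$-th coordinate $0$ and all other coordinates $1$. Form the projective bundle
\[
Z=\PP(\lambda_1,-\lambda_1,\lambda_2,-\lambda_2,\lambda_3,-\lambda_3,\mu_1,\dots,\mu_r)\longrightarrow Y'.
\]
Let $z_i$ be the point over $y_i$ at which only the coordinate belonging to $\mu_i$ is non-zero, and put $S=\{z_1,\dots,z_r\}$. Let $S'$ be a set of $r$ points over $y_0$, at each of which exactly the first six coordinates are non-zero.

\begin{proposition}\label{prop:points}
Each of $S$ and $S'$ has an affine neighborhood in $Z$. Moreover:
\begin{enumerate}[(i)]
\item If $\Lambda\cap\Tin\ne\emptyset$, then $S\cup S'$ has an affine neighborhood.
\item If $S\cup S'$ has an affine neighborhood, then $\Lambda\cap\Tout$ contains a non-empty open subset of $\Lambda$.
\end{enumerate}
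\end{proposition}

\begin{proof}
For small rational $\varepsilon>0$, all coordinates of $s_i(\mu_i-\varepsilon\one)$ are positive. By Proposition~\ref{prop:variety}(iii) and Lemma~\ref{lem:bundle}, we get $\xi-\varepsilon\one\in\Omega_{z_i}$ for all $i$. So $S$ has an affine neighborhood. So does $S'$, as it lies in a single fiber.

(i) Choose a rational $\lambda\in\Lambda\cap\Tin$, and scale it down until it is a convex combination of the $\pm\lambda_\alpha$. For small $\varepsilon$ we have $\lambda-\varepsilon\one\in\Tin$. By Proposition~\ref{prop:variety}(ii) and Lemma~\ref{lem:bundle}, the class $\xi-\varepsilon\one$ also lies in $\Omega_z$ for all $z\in S'$. Now apply Lemma~\ref{lem:cones}(v).

(ii) Let $L=h\xi+d$ lie in $\Omega_z$ for all $z\in S\cup S'$. A multiple of $L$ has a section not vanishing at $z_i$. By \eqref{eq:sections}, a multiple of $d+h\mu_i$ then has a section not vanishing at $y_i$. So $d_i\le0$ by Proposition~\ref{prop:variety}(iii). By Lemma~\ref{lem:cones}(ii), the same argument applies to $L+\varepsilon\one$ for small $\varepsilon>0$. Hence $d_i<0$ for all $i$.

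Applying \eqref{eq:sections} at a point of $S'$, we find a rational $\lambda\in\Lambda$ such that $d+\lambda$ is $\QQ$-effective. For every rational $\lambda'\in\Lambda$ close to $\lambda$, write
\[
\lambda'=(d+\lambda)+(\lambda'-\lambda-d).
\]
The second summand has positive coordinates, so $\lambda'$ is $\QQ$-effective. By Proposition~\ref{prop:variety}(i), the closed cone $\Tout$ contains a neighborhood of $\lambda$ in $\Lambda$.
\end{proof}

\section{Applications to schematic points and moduli spaces}\label{sec:applications}

In this section, we prove the main theorem and derive its consequences for the criteria of \cite{FHWZ}.

\subsection{Quotients by free involutions}

\begin{theorem}\label{thm:main}
There is an integer $n_0$ with the following property. For every $n\ge n_0$ there is an algorithm that assigns to each Turing machine a smooth complete variety $T$ of dimension $n$, a free involution $\sigma$ of $T$, and a point $x$ of $X=T/\sigma$, such that the following are equivalent:
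\begin{enumerate}[(i)]
\item the machine halts;
\item $X$ is a scheme;
\item $x$ is a schematic point of $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix the Cartan datum of Theorem~\ref{thm:tits}, and fix $Y',y_0,\dots,y_r$ as in Proposition~\ref{prop:variety}. These do not depend on the machine. Given a machine, form $\Lambda$, and then $Z$, $S$ and $S'$. By Theorem~\ref{thm:tits} and Proposition~\ref{prop:points}, the machine halts if and only if $S\cup S'$ has an affine neighborhood in $Z$.

\smallskip\noindent\textit{Step 1: reduction to one orbit.}
For an open subset $U\subseteq Z$, let $U^{(r)}$ be the quotient by the symmetric group of the variety of $r$-tuples of distinct points of $U$. This is a smooth separated algebraic space, and it is a quasi-affine variety when $U$ is affine. Choose affine neighborhoods $U$ of $S$ and $U'$ of $S'$, and put
\[
V=\big(U^{(r)}\times U'^{(r)}\big)\cup\big(U'^{(r)}\times U^{(r)}\big)\subseteq Z^{(r)}\times Z^{(r)}.
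\]
This is a smooth variety of dimension $2r\dim Z$, which is independent of the machine. Let $\sigma$ exchange the two factors, and let $v=(S,S')$. We claim that $\{v,\sigma v\}$ has an affine neighborhood in $V$ if and only if $S\cup S'$ has one in $Z$.

If $U''\supseteq S\cup S'$ is an affine open, then $v$ and $\sigma v$ lie in the quasi-affine open subset $V\cap(U''^{(r)}\times U''^{(r)})$.

Conversely, the preimage of an affine neighborhood of $\{v,\sigma v\}$ is an affine open subset $\mathcal U\subset Z^{2r}$. Every $z\in S\cup S'$ is the first coordinate of some point $(z,\mathbf t)\in\mathcal U$. Let $D$ be the reduced divisor complementary to $\mathcal U$. Its restriction to $Z\times\{\mathbf t\}$ has affine complement containing $z$, so the class of this restriction lies in $\Omega_z(Z)$. As $Z$ is smooth and rational, we have $\Pic(Z^{2r})=\Pic(Z)^{2r}$ \cite[Lem.~6.6]{San}. So this class does not depend on $\mathbf t$, and the claim follows from Lemma~\ref{lem:cones}(v).

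\smallskip\noindent\textit{Step 2: the complete variety.}
Apply Theorem~\ref{thm:isolate} to $(V,\sigma,v)$. It yields a variety of dimension at most $n_0-1$, for a constant $n_0$ independent of the machine. Take for $T$ the product in Corollary~\ref{cor:isolate}, with $l$ chosen so that the dimension is $n$, and take for $x$ the point described there. Then (i), (ii) and (iii) are equivalent.

\smallskip\noindent\textit{Step 3: effectivity.}
The variety $Z$ and the sets $S,S'$ are given by explicit formulas in $\Lambda$. We find $U$ and $U'$ by enumerating open immersions of affine varieties into $Z$. This search ends by Proposition~\ref{prop:points}, whether or not the machine halts. Invariant rings of finite groups are computable, so we can compute $(V,\sigma,v)$.

Corollary~\ref{cor:isolate} applies to any data with the properties listed in Theorem~\ref{thm:isolate}. We therefore enumerate all candidates for these data of dimension less than $n_0$, each together with candidates for the following witnesses:
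\begin{itemize}
\item a surjection from a projective variety, for completeness;
\item a line bundle and, over an affine cover of $V'$, finitely many sections whose non-vanishing loci are given affine charts covering $T'$, for the quasi-projectivity of $p$;
\item a finite cover of the complement of $p^{-1}\{v,\sigma v\}$ by invariant affine charts, for property (b).
\end{itemize}
The validity of the witnesses and all remaining conditions can be decided on affine charts by elimination theory. By Theorem~\ref{thm:isolate} and Chow's lemma, the search ends.
\end{proof}

Since the halting problem is undecidable, Theorem~\ref{intro:main} follows.

\subsection{Schematic fibers and moduli spaces}

\begin{corollary}\label{cor:main}
Each of the following problems is undecidable over $\overline{\QQ}$.
\begin{enumerate}[(i)]
\item Given a point $x$ of a smooth proper integral algebraic space $X$, decide whether $\dim\Fib_x(X)=0$.
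\item Given two points of a smooth complete variety, decide whether they have a common affine neighborhood.
\item Given a reductive group $G$ acting on a smooth quasi-affine variety $U$ such that $[U/G]$ has a proper good moduli space, decide whether this moduli space is a scheme.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $(T,\sigma,x)$ be as in Theorem~\ref{thm:main}. By \cite[\S4.3]{FHWZ}, the point $x$ is schematic if and only if its schematic fiber has dimension $0$. This gives (i). For (ii), take the two points of $T$ over $x$.

For (iii), let $D_1,\dots,D_l$ be the complements of the members of an affine cover of $T$. Let $U\to T$ be the fiber product of the $\mathbb G_m$-torsors of the line bundles $\cO(D_\alpha)$ and $\sigma^*\cO(D_\alpha)$. Then $U$ is covered by affine non-vanishing loci of global functions, so it is quasi-affine. The reductive group $G=(\mathbb G_m^l\times\mathbb G_m^l)\rtimes\ZZ/2\ZZ$ acts freely on $U$, and $[U/G]=T/\sigma$ is its own good moduli space.
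\end{proof}

\begin{remark}
Apply Theorem~\ref{thm:main} to a machine that searches for a contradiction in ZFC. If ZFC is consistent, we obtain a smooth proper algebraic space over $\overline{\QQ}$ that is not a scheme, although ZFC does not prove that it is not a scheme.
\end{remark}

\end{document}
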